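\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theo}{Theorem}[section]
\newtheorem{Lem}[Theo]{Lemma}
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Cor}[Theo]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{c_{\mathrm{EHZ}}}
\newcommand{\cH}{c_{\mathrm{HZ}}}
\DeclareMathOperator{\inte}{int}

\title{Broken Loops and the Cylindrical Capacity\\ of Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the thinnest symplectic cylinder into which a convex body of $\R^{2n}$ can be squeezed. In the first part we bound the cylindrical capacity of a compact set by the time that a suitable Hamiltonian flow takes to cross it. In the second we build such a flow out of a broken loop. It follows that, in every dimension, the cylindrical capacity and the displacement energy of a convex body both equal the least action of a closed characteristic on its boundary. This was known in dimension at most four.
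\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is Gromov's non-squeezing problem \cite{Gr}, with the ball replaced by an arbitrary convex body $K\subset\R^{2n}$. Let $c^Z(K)$ be the infimum of the areas of the cylinders into which $K$ can be mapped symplectically. Let $\cE(K)$ be the Ekeland--Hofer--Zehnder capacity, the least action of a closed characteristic on $\partial K$. It has been known since \cite{EH}, \cite{HZ} that $\cE(K)\le c^Z(K)$. We prove that
$$
c^Z(K)=\cE(K)
$$
for every $K$ and every $n$, and that this number is also the displacement energy of $K$. Section \ref{s2} gives a general way of squeezing a compact set, and section \ref{s3} applies it to convex bodies.

The question is one half of the strong Viterbo conjecture, according to which all normalized capacities agree on convex bodies (see \cite{Os}, \cite{GHR}). The Gromov width is the smallest of these capacities and the cylindrical capacity is the largest, so the conjecture says that both are equal to $\cE$. For the Gromov width this was disproved by Haim-Kislev and Ostrover \cite{HKO}. For the cylindrical capacity it was proved in $\R^4$ by Abbondandolo, Edtmair and Kang \cite{AEK}, building on \cite{Ed}. Their proof uses disk-like global surfaces of section, and is specific to that dimension. In higher dimensions the equality was known for toric domains that are convex \cite{GHR}, \cite{CH}, and for domains $C^2$-close to a ball \cite{ABE}. Gluskin and Ostrover \cite{GO} proved it up to a factor $4$ for centrally symmetric bodies. As far as we know, the general case was open for every $n\ge3$.

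Our construction has features in common with the method of Viterbo in \cite{V}. There the orbits of a fibrewise convex Hamiltonian are cut into $r$ pieces, and its Floer cohomology is read off from the Legendre dual functional on broken loops. The link between Floer theory and finite dimensions is made by Hamiltonians that depend on an auxiliary variable. In \cite{V} this computes an invariant. Here we construct a map. A single broken loop gives a family of affine Hamiltonians, the auxiliary variable being the index of a vertex. Eliminating this variable by a minimum produces the flow that squeezes $K$, with a bound that does not depend on $r$.

The dual functional of a convex body is due to Clarke \cite{Cl}. Its restriction to polygons was studied by Haim-Kislev \cite{HK}. From her work we take the idea of permuting the edges of a loop, and her subadditivity theorem for hyperplane cuts suggested sweeping $K$ by hyperplanes attached to the chords of the loop. The new point is that, once the edges are in the best order, a characteristic of the resulting polyhedral hypersurfaces cannot come back to a face it has left.

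\section{Transit times bound the cylindrical capacity}\label{s2}

We work in $\R^{2n}$ with $\omega=\sum dq_i\wedge dp_i$. The Hamiltonian vector field of $f$ is defined by $\omega(X_f,\cdot)=-df$, and we set
$$
\{f,g\}=dg(X_f)=\omega(X_f,X_g).
$$
Thus $\{f,g\}$ is the derivative of $g$ along the flow of $f$, and $X_{q_1}=\partial/\partial p_1$. We write $\R^{2n}=\R^2\times\R^{2n-2}$, and $\omega'$ denotes the symplectic form of the second factor.

Let $Z(\alpha)=\{\pi(q_1^2+p_1^2)<\alpha\}$. For a nonempty compact set $K$ we put
$$
c^Z(K)=\inf\{\alpha\mid \Phi(K)\subset Z(\alpha)\text{ for some symplectomorphism }\Phi\text{ of }\R^{2n}\}.
$$
If an open disk and an open rectangle have the same area, any compact subset of one is mapped into the other by an area preserving diffeomorphism of the plane \cite{Mo}. So in this definition we may replace $Z(\alpha)$ by
$$
Z'(\alpha)=(0,\alpha)\times(0,1)\times\R^{2n-2}.
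$$

\begin{defn}
A smooth function $G$ on $\R^{2n}$ is \emph{admissible} if $dG$ is bounded, and there are an affine function $h$ and a constant $\beta>0$ such that $\{G,h\}\ge\beta$ everywhere. Its flow $\varphi^t$ is then complete. The \emph{transit time} of $K$ at level $a$ is
$$
\tau_G(a)=\max\{t\ge0\mid \text{there is }x\in K\text{ with }G(x)=a\text{ and }\varphi^t(x)\in K\},
$$
with $\tau_G(a)=0$ if $a\notin G(K)$.
\end{defn}

The orbit is allowed to leave $K$ between the times $0$ and $t$. Since $h$ grows along it at rate at least $\beta$, we have
\begin{equation}\label{crude}
\tau_G\le \frac1\beta\Big(\max_Kh-\min_Kh\Big).
\end{equation}
The set of pairs $(x,t)\in K\times[0,\infty)$ with $\varphi^t(x)\in K$ is therefore compact. Hence the maximum is attained, and $\tau_G$ is upper semicontinuous.

\begin{Theo}\label{transit}
For $K$ compact and $G$ admissible,
$$
c^Z(K)\le\int_\R\tau_G(a)\,da .
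$$
\end{Theo}

We need two changes of coordinates. The first turns $G$ into a coordinate function.

\begin{Lem}\label{straight}
There is a symplectomorphism $\Psi$ of $\R^2\times\R^{2n-2}$ such that
$$
G(\Psi(a,s,w))=a,\qquad \varphi^t(\Psi(a,s,w))=\Psi(a,s+t,w).
$$
\end{Lem}

\begin{proof}
The function $h$ is not constant, so after an affine symplectic change of coordinates we may assume $h=p_1$. Then $\partial G/\partial q_1=\{G,p_1\}\ge\beta$. For each $(a,w)\in\R\times\R^{2n-2}$ there is thus a unique point $\iota(a,w)$ of the form $(q_1,0,w)$ at which $G=a$, and $\iota$ is a diffeomorphism onto the hyperplane $\{p_1=0\}$. Along the flow $\dot p_1\ge\beta$, so each orbit meets this hyperplane exactly once, and transversally. Hence
$$
\Psi(a,s,w)=\varphi^s(\iota(a,w))
$$
is a diffeomorphism, and it satisfies the two identities.

The form $\Psi^*\omega$ is invariant under translations in $s$. Its contraction with $\partial/\partial s$ is $-da$, and its restriction to $\{s=0\}$ is $\iota^*\omega=\omega'$. These three properties determine a two-form, and $da\wedge ds+\omega'$ has them too.
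\end{proof}

The second lets us slide each orbit along itself by an arbitrary amount. It is the usual suspension of a Hamiltonian isotopy (see for instance \cite{LM}), with the frozen variable $a$ playing the role of time.

\begin{Lem}\label{slide}
Let $\chi$ be a smooth compactly supported function on $\R\times\R^{2n-2}$. There is a symplectomorphism of $\R^{2n}$ of the form
$$
(a,s,w)\longmapsto\big(a,\;s-\chi(a,w),\;\psi_a^{-1}(w)\big).
$$
\end{Lem}

\begin{proof}
Put $\chi_a=\chi(a,\cdot)$, and define $\psi_a$ by $\psi_0=\mathrm{id}$ and $\partial_a\psi_a=X_{\chi_a}\circ\psi_a$. The inverse of the above map is $\Theta(a,s,w)=(a,\,s+\chi_a(\psi_a(w)),\,\psi_a(w))$, and
$$
\Theta^*\omega=da\wedge ds+da\wedge\psi_a^*d\chi_a+\psi_a^*\omega'+da\wedge\psi_a^*\big(\omega'(X_{\chi_a},\cdot)\big).
$$
The second and fourth terms cancel, and $\psi_a^*\omega'=\omega'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transit}]
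Fix $\varepsilon>0$ and an interval $I=[a_0,a_1]$ containing $G(K)$ in its interior. A bounded upper semicontinuous function on $I$ is a decreasing limit of continuous functions. So there is a smooth function $\tau:\R\to(0,\infty)$, constant near $\pm\infty$, such that
$$
\tau>\tau_G\ \text{ on }I,\qquad \alpha:=\int_I\tau<\int_\R\tau_G+\varepsilon .
$$

Let $K'=\Psi^{-1}(K)$, and let $Y$ be its image by the projection $(a,s,w)\mapsto(a,w)$. Take $y=(a_y,w_y)\in Y$. By Lemma \ref{straight}, the fibre of $K'$ over $y$ is a compact subset of $\R$ of diameter at most $\tau_G(a_y)<\tau(a_y)$. So there is a constant $\kappa_y$ such that
$$
0<s-\kappa_y<\tau(a)
$$
for all $(a,s,w)\in K'$ lying over $y$. As $K'$ is compact, the same holds over an open neighbourhood $U_y$ of $y$.

Choose finitely many nonnegative smooth functions $\rho_y$, with compact support in $U_y$, whose sum is $1$ on $Y$. Then $\chi=\sum\rho_y\kappa_y$ satisfies
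$$
0<s-\chi(a,w)<\tau(a)\qquad\text{on }K'.
$$
The map of Lemma \ref{slide} therefore sends $K'$ into
$$
\{a_0<a<a_1,\ 0<s<\tau(a)\}\times\R^{2n-2}.
$$
Finally, the area preserving diffeomorphism $(a,s)\mapsto\big(\int_{a_0}^a\tau,\ s/\tau(a)\big)$ of the first factor takes this set onto $Z'(\alpha)$.
\end{proof}

\section{The equality of \protect\boldmath$c^Z(K)$\protect\unboldmath\ and \protect\boldmath$\cE(K)$\protect\unboldmath}\label{s3}

A convex body is a compact convex set $K$ with nonempty interior. We set $\cE(K)=\cH(\inte K)$, where $\cH$ is the Hofer--Zehnder capacity. The displacement energy $e(K)$ is the infimum of $\int_0^1(\max H_t-\min H_t)\,dt$ over the compactly supported Hamiltonians whose time one map sends $K$ off itself. We shall use the following classical results.

\begin{itemize}
\item[(A)] The capacity $\cH$ of open subsets of $\R^{2n}$ is monotone under symplectic embeddings, and $\cH(\lambda U)=\lambda^2\cH(U)$, $\cH(Z(\alpha))=\alpha$ (\cite{HZ}, chapter 3).
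\item[(B)] If $\partial K$ is smooth and has positive curvature, then $\cE(K)$ is the least action of a closed characteristic on $\partial K$, and this minimum is attained (\cite{HZ}, chapter 3).
\item[(C)] One has $\cH(\inte K)\le e(K)$ (\cite{Ho}, and \cite{HZ}, chapter 5).
\end{itemize}

For a nonempty compact set $K$, a vector $v$, and a piecewise $C^1$ loop $z$ in $\R^{2n}$, put
$$
|v|_K=\max_{x\in K}\omega(x,v),\qquad
\ell_K(z)=\int|\dot z|_K\,dt,\qquad
A(z)=\frac12\int\omega(z,\dot z)\,dt .
$$
Note that $\ell_K(z)\ge\int\omega(x,\dot z)\,dt=0$ for any $x\in K$. Clarke's dual problem is
$$
c^*(K)=\inf\Big\{\frac{\ell_K(z)^2}{4A(z)}\ \Big|\ A(z)>0\Big\}.
$$

Here is the main result.

\begin{Theo}\label{main}
For every $n\ge1$ and every convex body $K\subset\R^{2n}$,
$$
c^Z(K)=e(K)=\cE(K)=c^*(K).
$$
\end{Theo}

\begin{rem}
The last equality is classical. The cylindrical capacity is often defined by means of symplectic embeddings of $\inte K$, which need not extend to $\R^{2n}$. By (A), that number lies between $\cE(K)$ and $c^Z(K)$, so the theorem computes it as well. We do not claim that $\inte K$ embeds in the cylinder of area exactly $\cE(K)$.
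\end{rem}

The work lies in the inequality $c^Z(K)\le c^*(K)$, which holds for every nonempty compact set. We begin by translating a broken loop into a family of Hamiltonians.

\begin{defn}
A \emph{chain} of height $\ell$ for $K$ is a sequence $u_1,\dots,u_r$ of affine functions, $r\ge2$, such that
\begin{itemize}
\item[(i)] $0\le u_1\le u_2\le\dots\le u_r\le\ell$ on $K$;
\item[(ii)] the constants $b_{ij}=\{u_i,u_j\}$ satisfy $b_{ij}\ge0$ for all $i<j$;
\item[(iii)] the \emph{weight} $B=\sum_{j=1}^{r-1}b_{j,j+1}$ is positive.
\end{itemize}
The chain is \emph{strict} if all the inequalities in (i) and (ii) are strict.
\end{defn}

\begin{Lem}\label{polygon}
If $z$ is a closed polygon with $A(z)>0$, then $K$ has a chain of height $\ell_K(z)$ and of weight at least $2A(z)$.
\end{Lem}

\begin{proof}
Let $e_1,\dots,e_r$ be the edge vectors of $z$, so that $\sum e_i=0$. We have
$$
\ell_K(z)=\sum_i|e_i|_K,\qquad A(z)=\frac12\sum_{i<j}\omega(e_i,e_j).
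$$
Permuting the edges gives a closed polygon of the same length. We may therefore assume that no permutation increases $A$.

Put $z_i=e_1+\dots+e_i$. For $i<j$, exchanging the two blocks $(e_1,\dots,e_i)$ and $(e_{i+1},\dots,e_j)$ changes $A$ by $-\omega(z_i,z_j-z_i)=-\omega(z_i,z_j)$. Hence
$$
\omega(z_i,z_j)\ge0\qquad\text{for } i<j.
$$
Now set
$$
u_i(x)=\sum_{k\le i}\big(|e_k|_K-\omega(x,e_k)\big).
$$
Each term is nonnegative on $K$, and $u_r$ is the constant $\ell_K(z)$. This gives (i). Since $X_{u_i}=-z_i$, we have $b_{ij}=\omega(z_i,z_j)$, which gives (ii). Finally $B=\sum_j\omega(z_j,e_{j+1})=2A(z)$.
\end{proof}

\begin{Prop}\label{chain}
If the compact set $K$ has a chain of height $\ell$ and weight $B$, then
$$
c^Z(K)\le\frac{\ell^2}{2B}.
$$
\end{Prop}

By Lemma \ref{strict} in the Appendix, it is enough to treat a strict chain. Let us fix one. Choose positive constants $\eta,\beta,\beta'$ such that
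$$
u_{i+1}-u_i\ge\eta\ \text{ on }K,\qquad \beta\le b_{ij}\le\beta'\ \text{ for }i<j.
$$
Define levels $0=D_1<D_2<\dots<D_r=\ell$ by
$$
D_{j+1}-D_j=\frac{\ell}{B}\,b_{j,j+1}.
$$

We are going to apply Theorem \ref{transit} to a function $G$ designed as follows. For $D_j<a<D_{j+1}$, the relevant part of the level $\{G=a\}$ is close to the boundary of the polyhedron
$$
\{u_1\ge D_1,\ \dots,\ u_j\ge D_j,\ u_{j+1}\ge a\}.
$$
Only the last face moves with $a$, so the flow runs very fast along the others. Condition (ii) will prevent an orbit from returning to the last face.

Let $0<\delta<\eta$. For each $i$ choose a smooth function $\phi_i:\R\to\R$ with
$$
\phi_i(u)=u\ \text{ for }u\le D_i,\qquad 1\le\phi_i'\le M,\qquad \phi_i'(u)=M\ \text{ for }u\ge D_i+\delta/M,
$$
where $M=1+1/\delta$. Since $\phi_i(D_i+\delta/M)\le D_i+\delta$, we have
\begin{equation}\label{steep}
\phi_i(u)\ge D_i+\delta\quad\Longrightarrow\quad u>D_i\ \text{ and }\ \phi_i'(u)=M.
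\end{equation}
Let $\mu:\R^r\to\R$ be the smoothed minimum of Lemma \ref{min}, and set
$$
G=\mu\big(\phi_1(u_1),\dots,\phi_r(u_r)\big).
$$
Denote by $\lambda_i$ the $i$-th partial derivative of $\mu$ at $(\phi_1(u_1),\dots,\phi_r(u_r))$, seen as a function on $\R^{2n}$. By Lemma \ref{min}, the $\lambda_i$ are nonnegative with sum $1$, and
\begin{equation}\label{active}
\phi_i(u_i)\ge G\ \text{ everywhere},\qquad \phi_i(u_i)\le G+\delta\ \text{ wherever }\lambda_i>0 .
\end{equation}
The differential $dG=\sum\lambda_i\phi_i'(u_i)\,du_i$ is bounded, and along the flow of $G$
\begin{equation}\label{flow}
\dot u_m=\sum_i\lambda_i\,\phi_i'(u_i)\,b_{im}.
\end{equation}

For $h=u_r-u_1$ we have $\{u_i,h\}=b_{ir}+b_{1i}\ge\beta$ for every $i$. Hence $\{G,h\}\ge\beta$, and $G$ is admissible. On $K$ we have $0<h<\ell$, $\phi_i(u_i)\ge u_i>0$ and $\phi_r(u_r)=u_r<\ell$. By (\ref{crude}) and (\ref{active}), it follows that
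\begin{equation}\label{rough}
\tau_G\le\ell/\beta,\qquad G(K)\subset[-\delta,\ell].
\end{equation}

The next lemma is the main step.

\begin{Lem}\label{key}
Let $1\le j<r$ and $D_j+\delta\le a\le D_{j+1}-\delta$. Then
$$
\tau_G(a)\le\frac{a-D_j}{b_{j,j+1}}+C\delta,\qquad\text{where }\ C=\frac{\ell+1}{\beta}+\frac{\beta'}{\beta^2}.
$$
\end{Lem}

\begin{proof}
Write $k=j+1$. At every point of $\{G=a\}$, whether in $K$ or not, the following two facts hold.
\begin{itemize}
\item[(a)] For $i\le j$ we have $u_i>D_i$ and $\phi_i'(u_i)=M$. Indeed $\phi_i(u_i)\ge a\ge D_i+\delta$, so (\ref{steep}) applies.
\item[(b)] For $i\ge k$ we have $u_i\ge a$. If moreover $\lambda_i>0$, then $u_i\le a+\delta$ and $\phi_i'(u_i)=1$. This follows from (\ref{active}), because $a+\delta\le D_i$ and $\phi_i$ is increasing and equal to the identity on $(-\infty,D_i]$.
\end{itemize}
Let $x(t)$, $0\le t\le T$, be an orbit on this level with $x(0)$ and $x(T)$ in $K$. We regard the $u_i$ and $\lambda_i$ as functions of $t$, and we have to bound $T$.

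\medskip\noindent
\emph{Step 1: the indices $m>k$ never occur.} Since $x(0)\in K$, (b) gives
$$
u_m(0)\ge u_k(0)+\eta\ge a+\eta>a+\delta\qquad\text{for all }m>k.
$$
As long as $u_m>a+\delta$ for all $m>k$, the corresponding $\lambda_m$ vanish by (b). Only indices $i\le k$ then contribute to (\ref{flow}), so $\dot u_m>0$ for all $m>k$. These functions therefore stay at least $a+\eta$, and there is no first time at which one of them reaches $a+\delta$. Thus $\lambda_m=0$ on $[0,T]$ for all $m>k$.

Setting $\Lambda=\lambda_1+\dots+\lambda_j$, we get $\Lambda+\lambda_k=1$. By (a) and (b), equation (\ref{flow}) now gives
\begin{align}
\dot u_k&=M\sum_{i\le j}\lambda_ib_{ik}\ \ge\ M\beta\Lambda\ \ge\ 0,\label{uk}\\
\dot u_j&=M\sum_{i<j}\lambda_ib_{ij}-b_{jk}\lambda_k\ \le\ \frac{\beta'}{\beta}\,\dot u_k-b_{jk}\lambda_k.\label{uj}
\end{align}

\medskip\noindent
\emph{Step 2: the time spent on the fixed faces.} Both ends of the orbit are in $K$, so $u_k(T)-u_k(0)\le\ell$. Integrating (\ref{uk}), we obtain
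$$
\int_0^T\Lambda\,dt\le\frac{\ell}{M\beta}\le\frac{\ell\delta}{\beta}.
$$

\medskip\noindent
\emph{Step 3: the time spent on the moving face.} We claim that
$$
b_{jk}\int_0^T\lambda_k\,dt\le a-D_j+\delta+\frac{\beta'}{\beta}\,\delta .
$$
This is clear if $\lambda_k$ vanishes identically. Otherwise let $t_1$ be the supremum of the times in $[0,T]$ at which $\lambda_k>0$. The function $u_k$ is nondecreasing by (\ref{uk}), so (b) yields
$$
a\le u_k(0)\le u_k(t_1)\le a+\delta .
$$
Since $x(0)\in K$ we have $u_j(0)<u_k(0)\le a+\delta$, while $u_j(t_1)>D_j$ by (a). Integrating (\ref{uj}) over $[0,t_1]$, we find
$$
b_{jk}\int_0^{t_1}\lambda_k\,dt\le u_j(0)-u_j(t_1)+\frac{\beta'}{\beta}\big(u_k(t_1)-u_k(0)\big)\le a+\delta-D_j+\frac{\beta'}{\beta}\,\delta .
$$
As $\lambda_k=0$ on $(t_1,T]$, the claim follows.

\medskip
Since $T=\int_0^T(\Lambda+\lambda_k)\,dt$ and $b_{jk}\ge\beta$, Steps 2 and 3 prove the lemma.
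\end{proof}

\begin{proof}[Proof of Proposition \ref{chain}]
The values $a\in[-\delta,\ell]$ not covered by Lemma \ref{key} lie within $\delta$ of some $D_j$, so they form a set of measure at most $2r\delta$. For these we use (\ref{rough}). Theorem \ref{transit} then gives
$$
c^Z(K)\le\int_\R\tau_G\le\sum_{j=1}^{r-1}\frac{(D_{j+1}-D_j)^2}{2b_{j,j+1}}+C\ell\delta+\frac{2r\ell}{\beta}\,\delta .
$$
By the choice of the $D_j$, the sum equals
$$
\frac{\ell^2}{2B^2}\sum_{j=1}^{r-1}b_{j,j+1}=\frac{\ell^2}{2B}.
$$
None of $C,r,\ell,\beta$ depends on $\delta$, so we may let $\delta$ go to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We show that
$$
\cE(K)\le e(K)\le c^Z(K)\le c^*(K)\le\cE(K).
$$
The first inequality is (C).

For the second, suppose $\Phi(K)\subset Z'(\alpha)$. Let $\rho:\R^{2n}\to[0,1]$ be smooth, with compact support in $\{0<q_1<\alpha\}$, and equal to $1$ near $\Phi(K)+[0,1]\,\partial/\partial p_1$. The Hamiltonian $\rho\,q_1$ has values in $[0,\alpha]$. Its time one map translates $\Phi(K)$ by $1$ in the direction $p_1$, and so displaces it. Hence $(\rho\,q_1)\circ\Phi$ displaces $K$, and $e(K)\le\alpha$.

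For the third, Lemma \ref{polygon} and Proposition \ref{chain} give
$$
c^Z(K)\le\frac{\ell_K(z)^2}{4A(z)}
$$
for every closed polygon with $A(z)>0$. Now let $z$ be any piecewise $C^1$ loop with $A(z)>0$. A polygon inscribed in $z$ has length at most $\ell_K(z)$, because $|\cdot|_K$ is sublinear. Its action tends to $A(z)$ when the mesh tends to $0$. So the inequality holds for $z$ as well.

For the fourth, translate $K$ so that $0\in\inte K$, which changes none of the quantities involved. Given $\lambda>1$, choose a convex body $K_1$, with smooth boundary of positive curvature, such that $K\subset K_1\subset\lambda K$. By (B) there is a closed characteristic $\gamma$ on $\partial K_1$ with $A(\gamma)=\cE(K_1)$. We parametrize it by $\dot\gamma=X_H(\gamma)$, where $H$ is a defining function of $\partial K_1$ increasing outwards. The linear form $x\mapsto\omega(x,\dot\gamma(t))=dH(\gamma(t))\,x$ attains its maximum over $K_1$ at $\gamma(t)$. Hence $\ell_{K_1}(\gamma)=2A(\gamma)$. Since $0\le\ell_K(\gamma)\le\ell_{K_1}(\gamma)$, we get from (A)
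$$
c^*(K)\le A(\gamma)=\cE(K_1)\le\lambda^2\cE(K).
$$
It remains to let $\lambda$ go to $1$.
\end{proof}

Everything known about $\cE$ now holds for $c^Z$ and $e$. For instance, the formula of \cite{HK} computes them for convex polytopes. We record three other consequences. For $\cE$, the second one is a theorem of Artstein-Avidan and Ostrover \cite{AO}.

\begin{Cor}
Let $K,K'\subset\R^{2n}$ and $K''\subset\R^{2m}$ be convex bodies.
\begin{itemize}
\item[(i)] Let $c$ be any function on open subsets of $\R^{2n}$ that is monotone under symplectic embeddings and satisfies $c(Z(\alpha))=\alpha$ for all $\alpha$. Then $c(\inte K)\le\cE(K)$.
\item[(ii)] $c^Z(K+K')^{1/2}\ge c^Z(K)^{1/2}+c^Z(K')^{1/2}$.
\item[(iii)] $c^Z(K\times K'')=\min\{c^Z(K),c^Z(K'')\}$.
\end{itemize}
Statements (ii) and (iii) also hold for the displacement energy.
\end{Cor}

\begin{proof}
For (i), note that $c(\inte K)\le c^Z(K)$. For (ii), use $c^Z=c^*$ and $\ell_{K+K'}=\ell_K+\ell_{K'}$.

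In (iii), let $c_0$ be the right hand side. Clearly $c^Z(K\times K'')\le c_0$. Conversely, any loop $(z,z'')$ in the product satisfies
$$
\ell_{K\times K''}(z,z'')^2\ge\ell_K(z)^2+\ell_{K''}(z'')^2\ge4c_0\big(A(z)+A(z'')\big),
$$
so that $c^*(K\times K'')\ge c_0$.
\end{proof}

\section{Appendix}

We prove here the two approximation lemmata used in section \ref{s3}. The first is the regularized maximum of complex analysis (\cite{De}, chapter I, \S5), with the signs reversed.

\begin{Lem}\label{min}
For every $\delta>0$ there is a smooth function $\mu:\R^r\to\R$ whose partial derivatives are nonnegative with sum $1$, and such that, for all $v\in\R^r$ and all $i$,
$$
v_i\ge\mu(v),\qquad\text{and}\qquad \partial_i\mu(v)>0\ \Longrightarrow\ v_i\le\mu(v)+\delta .
$$
\end{Lem}

\begin{proof}
Let $\theta$ be a smooth probability density on $\R^r$ with support in $[-\delta/2,0]^r$, and put
$$
\mu(v)=\int\min_k(v_k+y_k)\,\theta(y)\,dy .
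$$
This is a convolution, so it is smooth. It is nondecreasing in each variable, and $\mu(v_1+t,\dots,v_r+t)=\mu(v)+t$. This proves the statement on the partial derivatives. Moreover
$$
\min_kv_k-\delta/2\le\mu(v)\le\min_kv_k .
$$
Suppose $v_i>\mu(v)+\delta$. Then $v$ belongs to the open set where $v_i>\min_kv_k+\delta/2$. On this set, and for $y$ in the support of $\theta$, the minimum of the $v_k+y_k$ is never attained at $k=i$. So $\partial_i\mu$ vanishes there.
\end{proof}

The second rests on the total positivity of the Gaussian kernel, used in the same way in \cite{Wh}.

\begin{Lem}\label{strict}
Suppose the compact set $K$ has a chain of height $\ell$ and weight $B$. Then it has strict chains whose height and weight are arbitrarily close to $\ell$ and $B$.
\end{Lem}

\begin{proof}
For $0<\varepsilon<1$ put $u_i^\varepsilon=\sum_k\varepsilon^{(i-k)^2}u_k$. For $i<j$,
$$
\{u_i^\varepsilon,u_j^\varepsilon\}=\sum_{k<m}\Big(\varepsilon^{(i-k)^2+(j-m)^2}-\varepsilon^{(i-m)^2+(j-k)^2}\Big)\,b_{km}.
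$$
The second exponent exceeds the first by $2(j-i)(m-k)>0$, so every coefficient is positive. The $b_{km}$ with $k<m$ are nonnegative, and one of them is positive since $B>0$. Hence $\{u_i^\varepsilon,u_j^\varepsilon\}>0$.

As $\varepsilon\to0$, the affine function $u_i^\varepsilon$ converges to $u_i$. Given $\sigma>0$, take $\varepsilon$ so small that $|u_i^\varepsilon-u_i|<\sigma/2$ on $K$ for all $i$, and that $\sum_j\{u_j^\varepsilon,u_{j+1}^\varepsilon\}$ is within $\sigma$ of $B$. The functions $u_i^\varepsilon+i\sigma$ then form a strict chain of height $\ell+(r+1)\sigma$.
\end{proof}

\begin{thebibliography}{HKO}

\bibitem[ABE]{ABE} A. Abbondandolo, G. Benedetti, O. Edtmair, \emph{Symplectic capacities of domains close to the ball and Banach--Mazur geodesics in the space of contact forms}, arXiv:2312.07363.

\bibitem[AEK]{AEK} A. Abbondandolo, O. Edtmair, J. Kang, \emph{On closed characteristics of minimal action on a convex three-sphere}, arXiv:2412.01777.

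\bibitem[AO]{AO} S. Artstein-Avidan, Y. Ostrover, \emph{A Brunn--Minkowski inequality for symplectic capacities of convex domains}, Int. Math. Res. Not. (2008).

\bibitem[Cl]{Cl} F. H. Clarke, \emph{A classical variational principle for periodic Hamiltonian trajectories}, Proc. Amer. Math. Soc. 76 (1979), 186--188.

\bibitem[CH]{CH} D. Cristofaro-Gardiner, R. Hind, \emph{On the agreement of symplectic capacities in high dimension}, arXiv:2307.12125.

\bibitem[De]{De} J.-P. Demailly, \emph{Complex analytic and differential geometry}, Institut Fourier, Grenoble.

\bibitem[Ed]{Ed} O. Edtmair, \emph{Disk-like surfaces of section and symplectic capacities}, Geom. Funct. Anal. 34 (2024).

\bibitem[EH]{EH} I. Ekeland, H. Hofer, \emph{Symplectic topology and Hamiltonian dynamics}, Math. Z. 200 (1989), 355--378.

\bibitem[GO]{GO} E. D. Gluskin, Y. Ostrover, \emph{Asymptotic equivalence of symplectic capacities}, Comment. Math. Helv. 91 (2016), 131--144.

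\bibitem[Gr]{Gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem[GHR]{GHR} J. Gutt, M. Hutchings, V. G. B. Ramos, \emph{Examples around the strong Viterbo conjecture}, in: Symplectic Geometry, A Festschrift in Honour of Claude Viterbo's 60th Birthday, Springer, 2022, 677--698.

\bibitem[HK]{HK} P. Haim-Kislev, \emph{On the symplectic size of convex polytopes}, Geom. Funct. Anal. 29 (2019), 440--463.

\bibitem[HKO]{HKO} P. Haim-Kislev, Y. Ostrover, \emph{A counterexample to Viterbo's conjecture}, Ann. of Math. 203 (2026), 603--622.

\bibitem[Ho]{Ho} H. Hofer, \emph{Estimates for the energy of a symplectic map}, Comment. Math. Helv. 68 (1993), 48--72.

\bibitem[HZ]{HZ} H. Hofer, E. Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.

\bibitem[LM]{LM} F. Lalonde, D. McDuff, \emph{The geometry of symplectic energy}, Ann. of Math. 141 (1995), 349--371.

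\bibitem[Mo]{Mo} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965), 286--294.

\bibitem[Os]{Os} Y. Ostrover, \emph{When symplectic topology meets Banach space geometry}, Proceedings of the International Congress of Mathematicians, Seoul, 2014.

\bibitem[V]{V} C. Viterbo, \emph{Functors and computations in Floer homology with applications, Part II}, arXiv:1805.01316.

\bibitem[Wh]{Wh} A. M. Whitney, \emph{A reduction theorem for totally positive matrices}, J. Analyse Math. 2 (1952), 88--92.

\end{thebibliography}

\end{document}
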